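\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage,hyperref}
\DeclareMathOperator{\real}{Re}
\DeclareMathOperator{\imag}{Im}
\DeclareMathOperator{\sech}{sech}
\DeclareMathOperator{\dv}{div}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\X}{\mathcal X}
\newcommand{\m}{\mathfrak m}
\newcommand{\jb}[1]{\langle #1\rangle}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\title{Stable Non-uniqueness for the Complex Ginzburg--Landau Equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that loss of uniqueness after blowup can be a stable phenomenon for the dissipative complex Ginzburg--Landau equation. In one dimension, for every sufficiently large power and an open set of coefficients, there is an open ball in the energy space $L^2$ all of whose elements have a continuum of weak solutions satisfying the energy identity. Generic uniqueness therefore fails. In every higher dimension we obtain an open set of smooth, compactly supported radial data with the same property. The solutions blow up along a stable backward self-similar profile whose forward self-similar continuation is unstable. For large powers, both spectral problems reduce to explicit equations for a quotient of Gamma functions. The proof uses no computer assistance.
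\end{abstract}

\tableofcontents

\section{Introduction}

This paper concerns the initial value problem for the complex Ginzburg--Landau (CGL) equation
\begin{equation}\label{eq:CGL}
i\partial_tu+(1-i\epsilon)\Delta u+(1+i\delta)|u|^{2\sigma}u=0\quad\text{in }\R^d\times(0,\infty),\qquad u|_{t=0}=u_0,
\end{equation}
with $\epsilon,\delta,\sigma>0$. By a \emph{weak solution} we mean a distributional solution $u\in C([0,\infty),L^2)$ with $\nabla u\in L^2_{t,x}$ and $u\in L^{2\sigma+2}_{t,x}$. Such a solution can be tested against itself. It therefore satisfies
\begin{equation}\label{eq:energy}
\tfrac12\|u(t_2)\|_{L^2}^2+\int_{t_1}^{t_2}\!\!\int_{\R^d}\big(\epsilon|\nabla u|^2+\delta|u|^{2\sigma+2}\big)\,dx\,dt=\tfrac12\|u(t_1)\|_{L^2}^2,
\end{equation}
as well as the localized form of this identity. Every $u_0\in L^2$ has at least one weak solution \cite{GV}, see also \cite{DGL}. It is unique for as long as it is bounded.

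Dahne and \v Sver\'ak \cite{DS} recently showed that uniqueness can be lost at a singularity. For $d=3$, $\sigma=1$, $\delta=0$ and $\epsilon\approx0.1681$, they give a computer-assisted proof that an exactly self-similar blowup solution, of infinite energy, has more than one continuation. They state as their long-term goal an example with smooth, compactly supported data. They also leave open whether the scenario is stable under perturbation of the data. This second question decides whether the equation fails to determine the future only for exceptional data, or for a set of data that cannot be neglected. We show that for large powers the latter is the case.

\begin{theorem}[Informal version of Theorems \ref{thm:main} and \ref{thm:spectral}]\label{thm:informal}
For every sufficiently large $\sigma$ there is a non-empty open set of $(\epsilon,\delta)\in(0,\infty)^2$ for which the following holds.
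\begin{enumerate}
\item[(i)] If $d=1$, there is an open ball in $L^2(\R)$ such that every $u_0$ in the ball has a continuum of weak solutions.
\item[(ii)] For every $d\ge1$ there is $\bar u\in C_c^\infty(\R^d)$ such that every $u_0\in C_c^\infty(\R^d)$ which is close to $\bar u$ in the supremum norm, and radial if $d\ge2$, leads to self-similar blowup at a finite time $T$. The solution has a continuum of weak continuations past $T$. For some time after $T$ these are again classical solutions.
\end{enumerate}
\end{theorem}

By (i), the data with a unique solution are not dense in the energy space. Non-uniqueness occurs for real analytic data, and it has positive probability for every probability measure on $L^2(\R)$ of full support. The continuations separate by an amount that is bounded below over the whole ball.

The theorem has limitations. It does not cover the three-dimensional cubic equation of \cite{DS}, and the lower bound on $\sigma$ is not explicit. For $d\ge2$ the blowup takes place on a sphere, and we claim stability only under radial perturbations.

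The interest of the question comes largely from the analogy with the Navier--Stokes equation. For $d=1$ the critical Sobolev exponent of \eqref{eq:CGL} is $\frac12-\frac1\sigma$, which approaches the Navier--Stokes value $\frac12$ in our regime. Following the program of Jia and \v Sver\'ak \cite{JS}, Leray solutions have been shown to be non-unique for a singular force \cite{ABC} and for singular data \cite{HWY}; see also \cite{HQSZ}. Blowup has been announced with a smooth force \cite{OA1} and, as reported in \cite{Gev}, by Alp\"oge and Buckmaster without a force. What remains, as pointed out in \cite{DS}, is the possibility that the evolution is well defined for generic data. For the harmonic map heat flow, Biernat and Bizo\'n \cite{BB} found evidence that the generic singularity does have a unique continuation. Theorem \ref{thm:informal} shows that a principle of this kind cannot follow from parabolic smoothing, scale invariance and the energy identity alone.

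Self-similar singularities of \eqref{eq:CGL} were computed by Plech\'a\v c and \v Sver\'ak \cite{PS}, and Dahne and Figueras \cite{DF} proved their existence with computer assistance. Their stability was studied numerically in \cite{PS,BRW}. Stable blowup is known for the CGL equation with an amplifying nonlinearity \cite{MZ,CHNW}, which has no a priori energy bound. For the Schr\"odinger equation it is known in the slightly supercritical focusing case \cite{MRS}, see also \cite{Li}. It has also been obtained for a defocusing equation in dimension twelve, where a large power is used as well \cite{OA2}. These stability results do not address uniqueness after the blowup time.

\subsection{Self-similar solutions before and after blowup}

We put $q=2\sigma$, $\gamma=1/q$ and $h=\sqrt\gamma$, and write the coefficients as
\begin{equation}\label{eq:param}
\epsilon=\cot2\theta,\qquad\delta=\tan(\theta-\eta h).
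\end{equation}
After multiplying $x$ and $u$ by positive constants, \eqref{eq:CGL} becomes
\begin{equation}\label{eq:main}
u_t=a\Delta u+N(u),\qquad N(u)=\gamma b|u|^qu,\qquad a=e^{2i\theta},\qquad b=\frac{ie^{i(\theta-\eta h)}}{\sin(\theta+\eta h)}.
\end{equation}
The modulus of $b$ is chosen so that $\kappa:=b/a$ has real part $1$.

Let $\real z=\gamma$. In one dimension, $(-t)^{-z}Q(x/\sqrt{-t})$ and $t^{-z}\hat Q(x/\sqrt t)$ solve \eqref{eq:main} if the profiles satisfy
\begin{equation}\label{eq:profile}
aQ''\pm\Big(\frac y2Q'+zQ\Big)+N(Q)=0.
\end{equation}
Throughout, \emph{the upper sign refers to the forward profile $\hat Q$ and the lower sign to the backward profile $Q$}. The two solutions join at $t=0$ if the profiles have the same leading term $p|y|^{-2z}$ at infinity. Their stability is governed by the real-linear operators
\[
L_Q=a\partial_y^2-\frac y2\partial_y-z+DN(Q),\qquad L_{\hat Q}=a\partial_y^2+\frac y2\partial_y+z+DN(\hat Q).
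\]
Phase rotation and the translations in space and time give $L_Q$ the eigenvalues $0$, $\frac12$ and $1$, with eigenfunctions
\begin{equation}\label{eq:modes}
iQ,\qquad Q',\qquad zQ+\tfrac y2Q'.
\end{equation}
We need a pair of profiles for which $L_Q$ has no other instability, while $L_{\hat Q}$ has an unstable eigenvalue.

\subsection{The limit of large powers}

The following heuristic explains the choice \eqref{eq:param}. For small $h$, the potential $|Q|^q$ concentrates in a layer of width $h$ around the origin. In this layer it is described by Liouville's equation, as is familiar from elliptic problems with a large exponent \cite{AG}. Seen from outside, the nonlinearity acts as a point source. Self-similar profiles for a point nonlinearity are parabolic cylinder functions; Holmer and Liu \cite{HL} used this for the Schr\"odinger equation. The logarithmic derivative of such a profile at $0^+$ is $-F(z)/\sqrt a$, where
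\begin{equation}\label{eq:F}
F(\zeta)=\frac{\Gamma(\zeta+\frac12)}{\Gamma(\zeta)}.
\end{equation}
The jump condition at the origin then says that $F(z)$ is a positive multiple of $b/\sqrt a$, which has argument $\frac\pi2-\eta h$. We look for
\begin{equation}\label{eq:z}
z=h^2+ih\nu,\qquad\nu>0.
\end{equation}
As $h\to0$ the condition becomes
\begin{equation}\label{eq:branch}
\eta=\frac1\nu+\ell\nu,\qquad\ell:=2\log2.
\end{equation}

\subsection{Dependence on the parameters}

By \eqref{eq:param}, our coefficients lie below the curve $\delta=\sqrt{1+\epsilon^2}-\epsilon$, at a distance of order $\sigma^{-1/2}$. Equation \eqref{eq:branch} describes a branch with one turning point, like the first branch found numerically in \cite{PS}. We work on the part where $\nu$ is small. There the limiting eigenvalue equations for $L_Q$ are approximately $F(\lambda)\in\{F(0),F(\frac12),F(1)\}$, which leaves only the symmetry modes. The equation for $L_{\hat Q}$ is approximately $F(\lambda+\frac12)=F(\frac32)$, which gives an eigenvalue near $1$.

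The parameters are chosen in the following order: $\eta$ large, then $\theta$ small, then $h$ small.

\subsection{Proof strategy and organization of the paper}

In Section \ref{sec:nonlinear} we deduce stable non-uniqueness from three hypotheses on the profiles. Before the blowup time we use a Lyapunov--Perron argument in which the symmetry parameters are adjusted at the end, as in \cite{DoS}. After it we use the unstable-manifold mechanism of \cite{JS,DS}. The localization is done by an inner--outer decomposition, in the spirit of \cite{ABC2}.

The rest of the paper verifies the hypotheses. As in \cite{PS,DF,DS} we shoot from zero and from infinity, but we evaluate the matching conditions asymptotically. Section \ref{sec:shooting} states the three estimates that are needed, and Section \ref{sec:existence} derives the hypotheses from them. Sections \ref{sec:infinity} and \ref{sec:zero} treat the profiles. Sections \ref{sec:lin-infinity} and \ref{sec:lin-zero} treat the linearized equation for bounded $\lambda$, and Section \ref{sec:large} excludes large eigenvalues.

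We write $\jb y=(1+y^2)^{1/2}$, and $C_0$ for the continuous functions that vanish at infinity.

\section{Stable non-uniqueness from spectral information}\label{sec:nonlinear}

In this section $a$, $b$ and $q\ge8$ are fixed, with $\real a>0>\real b$. Constants may depend on them, on $d$ and on the profiles. Let $\X=L^2(\R)\cap C_0(\R)$. Eigenvalues refer to the complexified operators. We assume the following.
\begin{enumerate}
\item[(H1)] $Q$ and $\hat Q$ are smooth, even, nowhere vanishing solutions of \eqref{eq:profile} with the same $z$, and $\real z=\gamma$. For some $p\in\C$ both equal $p|y|^{-2z}+O(y^{-2})$ at infinity, and $yQ'(y)\to0$.
\item[(H2)] The only eigenvalues of $L_Q$ on $C_0(\R)$ with $\real\lambda\ge-\gamma/2$ are $0,\frac12,1$, and they are algebraically simple.
\item[(H3)] $L_{\hat Q}$ has an eigenvalue on $\X$ with $\real\lambda>\gamma$.
\end{enumerate}

\begin{lemma}\label{lem:semigroup}
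The operators $L_Q$ and $L_{\hat Q}$ generate strongly continuous semigroups on $C_0$ and $\X$, respectively. There are spectral projections $\Pi$, onto the real span of \eqref{eq:modes}, and $\hat\Pi\ne0$, of finite rank, such that for $s\ge0$
\begin{align*}
\|e^{sL_Q}(1-\Pi)\|&\le Ce^{-\gamma's},&\|e^{-sL_Q}\Pi\|&\le C,\\
\|e^{sL_{\hat Q}}(1-\hat\Pi)\|&\le Ce^{\alpha_-s},&\|e^{-sL_{\hat Q}}\hat\Pi\|&\le Ce^{-\alpha_+s}.
\end{align*}
Here $\gamma/3<\alpha_-<\alpha_+<\gamma/2<\gamma'$.
\end{lemma}

\begin{proof}
Without the potentials, the semigroups are
\[
S(s)\phi=e^{-zs}\big(e^{a(1-e^{-s})\partial^2}\phi\big)(e^{-s/2}\,\cdot),\qquad
\hat S(s)\phi=e^{zs}\big(e^{a(e^s-1)\partial^2}\phi\big)(e^{s/2}\,\cdot).
\]
We have $\|S(s)\|\le Ce^{-\gamma s}$ on $C_0$. The $L^2\to L^2$ and $L^2\to L^\infty$ bounds for the heat semigroup give $\|\hat S(s)\|\le Ce^{(\gamma-1/4)s}$ on $\X$.

The potentials are $O(\jb y^{-2})$. By the Arzel\`a--Ascoli theorem, $DN(Q)S(s)$ and $DN(\hat Q)\hat S(s)$ are compact for $s>0$. By Duhamel's formula, the full semigroups differ from $S$ and $\hat S$ by compact operators. Their essential growth bounds are thus at most $-\gamma$ and $\gamma-\frac14<0$. In any closed half-plane to the right of these bounds, the spectrum consists of finitely many eigenvalues of finite multiplicity, and the semigroup splits accordingly \cite[Corollary IV.2.11 and Theorem V.3.1]{EN}. We choose $[\alpha_-,\alpha_+]$ so that it contains no real part of an eigenvalue of $L_{\hat Q}$, and use (H2) and (H3).
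\end{proof}

We next set up the localization. Let $\mu>0$ be small and $\rho=\mu^{-3}$. Put $r=x$ if $d=1$ and $r=|x|-4\rho$ if $d\ge2$. For $d\ge2$ all functions on $\R^d$ will be radial. Let $\psi(r)$ be a standard cutoff at scale $\rho$, equal to $1$ for $|r|\le\rho$ and to $0$ for $|r|\ge2\rho$. Let $\chi(r)$ be a second one, equal to $1$ for $|r|\le2\rho$ and to $0$ for $|r|\ge3\rho$. The center of our open set is
\[
\bar u=\chi(r)Q(r)\in C_c^\infty(\R^d).
\]
For a function $U(r)$ we have
\[
a\big(\Delta(\chi U)-\chi U_{rr}\big)=\dv(A_1U)+A_0U,
\]
where $A_0$ and $A_1$ are smooth, supported in $\operatorname{supp}\chi$ and bounded by $C\mu^3$.

Given $\mathbf p=(T,r_*,\vartheta)$ near $\mathbf p_0=(1,0,0)$, let $\tau=|t-T|$ and $y=(r-r_*)/\sqrt\tau$. Let $u_*$ equal $e^{i\vartheta}\tau^{-z}Q(y)$ for $t<T$ and $e^{i\vartheta}\tau^{-z}\hat Q(y)$ for $t>T$. A direct computation shows that
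\begin{equation}\label{eq:ansatz}
u=\chi\,(u_*+v)+g
\end{equation}
solves \eqref{eq:main} for $t\neq T$, with datum $u_0$, provided that $v(r,t)$ and $g(x,t)$ solve
\begin{align}
v_t-av_{rr}&=\psi\big(N(u)-N(u_*)\big)&&\text{on }\R,\label{eq:inner}\\
g_t-a\Delta g&=\dv\big(A_1(u_*+v)\big)+A_0(u_*+v)+(1-\psi)N(u)-(\chi-\psi)N(u_*)&&\text{on }\R^d,\label{eq:outer}
\end{align}
with $v(0)=Q-u_*(0)$ and $g(0)=u_0-\bar u$. These equations are understood in Duhamel form.

On either side of $T$ we write $v=v_1+e^{i\vartheta}\tau^{-z}\phi(y,s)$, where $v_1$ solves $\partial_tv_1=a\partial_r^2v_1$. For $t<T$ we take $v_1=0$ and $s=\log(T/\tau)$. For $t>T$ we take $s=\log\tau$, and $v_1$ is specified below. Let $L$ be the linearized operator of the relevant profile, $K$ its potential, and $\mathcal N$ the remainder in the first order Taylor expansion of $N$ at that profile. With $\mathsf g=e^{-i\vartheta}\tau^z(v_1+g)$, equation \eqref{eq:inner} becomes
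\begin{equation}\label{eq:phi}
\partial_s\phi=L\phi+\mathcal F,\qquad\mathcal F=\psi K\mathsf g-(1-\psi)K\phi+\psi\,\mathcal N(\phi+\mathsf g).
\end{equation}
By (H1),
\begin{equation}\label{eq:Fbounds}
|K|\le C\jb y^{-2},\qquad|(1-\psi)K|\le C\mu^6\tau,\qquad|D\mathcal N(\varphi)|\le C\big(\jb y^{-1}|\varphi|+|\varphi|^q\big).
\end{equation}

\begin{proposition}[Stable blowup]\label{prop:before}
Let $\mu$ be small and let $u_0\in C_0(\R^d)$ satisfy $\|u_0-\bar u\|_\infty\le\mu^3$. Then for some $\mathbf p$ with $|\mathbf p-\mathbf p_0|\le\mu$, the system \eqref{eq:inner}--\eqref{eq:outer} has a solution on $[0,T)$ with
\[
\|v(t)\|_\infty\le C\mu\tau^{-\gamma/2},\qquad g\in C([0,T],C_0),\qquad\|g\|_\infty\le\mu^2.
\]
\end{proposition}

\begin{proof}
The initial value for $\phi$ is $\phi_{\mathbf p}=e^{-i\vartheta}T^zQ(r_*+\sqrt T\,\cdot)-Q$. By (H1) this is a $C^1$ function of $\mathbf p$ with values in $C_0$. It vanishes at $\mathbf p_0$, and its partial derivatives there are, up to sign, the functions \eqref{eq:modes}.

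Fix $\mathbf p$ with $|\mathbf p-\mathbf p_0|\le\mu$. We solve the Duhamel form of \eqref{eq:outer} together with
\[
\phi(s)=e^{sL_Q}(1-\Pi)\phi_{\mathbf p}+\int_0^se^{(s-s')L_Q}(1-\Pi)\mathcal F\,ds'-\int_s^\infty e^{(s-s')L_Q}\Pi\mathcal F\,ds'.
\]
We work in the set where $[\phi]:=\sup_se^{\gamma s/2}\|\phi(s)\|_\infty\le C_1\mu$ and $\|g\|_\infty\le\mu^2$, with $C_1$ a large constant. By \eqref{eq:Fbounds}, $[\mathcal F]\le C\mu^2$ on this set. The Lipschitz constant of $\mathcal F$ is $O(\mu)$ in $\phi$ and $O(1)$ in $g$. By Lemma \ref{lem:semigroup}, the same bounds hold for the two integrals.

For \eqref{eq:outer} we use $\|e^{at\Delta}\|\le C$ and $\|e^{at\Delta}\dv\|\le Ct^{-1/2}$ on $L^\infty$, and $|u_*+v|\le C\tau^{-\gamma}$. Where $\psi\ne1$ we have $|u|^q+|u_*|^q\le C\mu^6\tau^{-1/2}$. All the resulting singularities in time are integrable. The new value of $g$ is therefore $O(\mu^3)$, with Lipschitz constant $O(\mu^3)$ in $(\phi,g)$. For small $\mu$ the set is mapped into itself, and the map is a contraction for the norm $[\phi]+\mu^{-1}\|g\|_\infty$.

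The fixed point is continuous in $\mathbf p$ when $g$ is regarded as a function of $(x,t/T)$. Indeed, the map is continuous in $\mathbf p$ for fixed $(\phi,g)$, because $\mathcal F=O(e^{-\gamma s})$ decays faster than the weight. It remains to arrange $\phi(0)=\phi_{\mathbf p}$, that is,
\[
\Pi\phi_{\mathbf p}=-\int_0^\infty e^{-sL_Q}\Pi\mathcal F\,ds.
\]
The right side is $O(\mu^2)$, and the left side has an invertible derivative at $\mathbf p_0$. Brouwer's theorem gives a solution with $|\mathbf p-\mathbf p_0|\le\mu$.
\end{proof}

We now fix $\mu$. If $|v|+|g|\le C\tau^{-j\gamma}$ for some $j>0$, the source in \eqref{eq:inner} satisfies
\begin{equation}\label{eq:source}
|\psi(N(u)-N(u_*))|\le C\psi\,\tau^{-j\gamma}\Big(\frac1{\tau+(r-r_*)^2}+\tau^{-j}\Big).
\end{equation}
For $j\le\frac23$ the right side belongs to $L^1_t(L^1_r\cap L^2_r)$.

\begin{proposition}[Continuations]\label{prop:after}
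There are $t_0,c>0$, independent of $u_0$, such that the solution in Proposition \ref{prop:before} has extensions $(v^\varkappa,g^\varkappa)$, $\varkappa\in[0,1]$, to $[0,T+t_0]$ with $|v^\varkappa|\le C\tau^{-2\gamma/3}$ and $|g^\varkappa|\le1$. The corresponding functions \eqref{eq:ansatz} satisfy
\begin{equation}\label{eq:separation}
\|u^\varkappa(T+t_0)-u^{\varkappa'}(T+t_0)\|_{L^2}\ge c|\varkappa-\varkappa'|.
\end{equation}
\end{proposition}

\begin{proof}
For $t>T$ let
\[
v_1(t)=e^{at\partial^2}v(0)+\int_0^Te^{a(t-t')\partial^2}\psi\big(N(u)-N(u_*)\big)\,dt'.
\]
We apply \eqref{eq:source} with $j=\frac12$, and use the $L^1\to L^\infty$ bound for its first term. For $\tau\le1$ this gives
\[
\|v_1\|_\infty\le C+C\int_0^T(\tau')^{-\frac12-\frac\gamma2}(\tau+\tau')^{-\frac12}\,d\tau'\le C\tau^{-\gamma/2}.
\]

Fix $\alpha\in(\alpha_-,\alpha_+)$ and put $s_0=\log t_0$. For $\xi\in\operatorname{ran}\hat\Pi$ we solve the Duhamel form of \eqref{eq:outer}, starting from $g(T)$, together with
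\[
\phi(s)=e^{(s-s_0)L_{\hat Q}}\xi+\int_{-\infty}^se^{(s-s')L_{\hat Q}}(1-\hat\Pi)\mathcal F\,ds'-\int_s^{s_0}e^{(s-s')L_{\hat Q}}\hat\Pi\mathcal F\,ds'.
\]
We work in the unit ball of the norm $\sup_{0<\tau\le t_0}\max(\tau^{-\alpha}\|\phi\|_\X,\|g\|_\infty)$. The free terms $e^{(s-s_0)L_{\hat Q}}\xi$ and $e^{a\tau\Delta}g(T)$ have norm at most $\frac12$ if $\|\xi\|_\X\le c_1t_0^\alpha$ with $c_1$ small. We claim that the integral terms have size and Lipschitz constant $o(1)$ as $t_0\to0$.

In the unit ball, $\|\mathsf g\|_\infty\le C\tau^{\gamma/2}=o(\tau^\alpha)$. As a function of $y$, the cutoff satisfies $\|\psi\|_\X\le C\tau^{-1/4}$. For $\|\varphi\|_\infty\le C\tau^\alpha$, \eqref{eq:Fbounds} thus gives
\[
\|\psi D\mathcal N(\varphi)\|_\X\le C\big(\tau^\alpha+\tau^{q\alpha-1/4}\big)=o(1),
\]
because $q\alpha>\frac13$. With Lemma \ref{lem:semigroup} and the other bounds in \eqref{eq:Fbounds}, this proves the claim for $\phi$. In \eqref{eq:outer} we have $|v|\le C\tau^{-2\gamma/3}$ and $|u_*|\le C\tau^{-\gamma}$, and $|u|^q+|u_*|^q\le C\tau^{-2/3}$ where $\psi\ne1$. The Duhamel term and its Lipschitz constant are therefore bounded by $C(t_0^{1/2-\gamma}+t_0^{(1-2\gamma)/3})$. This proves the claim.

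For small $t_0$ we obtain a fixed point for each such $\xi$. Since $\|v-v_1\|_{L^2(dr)}\le\tau^{1/4-\gamma}\to0$ as $t\downarrow T$, the Duhamel form of \eqref{eq:inner} holds on the whole time interval.

Consider the solutions for $\xi$ and $\xi'$. By the Lipschitz bound, their difference at time $T+t_0$ satisfies
\[
e^{-i\vartheta}t_0^z(u-u')=(\xi-\xi')(y)+o(1)\|\xi-\xi'\|_\X
\]
uniformly on the set where $\chi=1$. As $\operatorname{ran}\hat\Pi$ has finite dimension, $\|\cdot\|_{L^2(-R,R)}$ is equivalent on it to $\|\cdot\|_\X$ for some $R$. We fix $t_0$ small and take $\xi=\varkappa\xi_0$, where $\|\xi_0\|_\X=c_1t_0^\alpha$. This gives \eqref{eq:separation}.
\end{proof}

\begin{theorem}\label{thm:main}
Assume (H1)--(H3).
\begin{enumerate}
\item[(a)] Let $d\ge1$ and let $u_0\in L^2\cap C_0(\R^d)$, radial if $d\ge2$, satisfy $\|u_0-\bar u\|_\infty\le\mu^3$. Then \eqref{eq:main} has weak solutions $u^\varkappa$, $\varkappa\in[0,1]$, with datum $u_0$ which satisfy \eqref{eq:separation}. All weak solutions with this datum coincide on $[0,T]$, and $\|u(t)\|_\infty\asymp(T-t)^{-\gamma}$ as $t\uparrow T$. Each $u^\varkappa$ is a classical solution in $\R^d\times(0,T+t_0)$ away from the set $\{r=r_*,\ t=T\}$.
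\item[(b)] Let $d=1$. There is an open ball in $L^2(\R)$ around $\bar u$ with the following property. Every weak solution with datum in the ball blows up at some time $T>0$, and it agrees on $[0,T]$ with a family of weak solutions $u^\varkappa$, $\varkappa\in[0,1]$, satisfying \eqref{eq:separation}.
\end{enumerate}
\end{theorem}

\begin{proof}
(a) Let $u=u^\varkappa$ be given by Propositions \ref{prop:before} and \ref{prop:after}. We first check that $u\in C([0,T+t_0],L^2)$. By (H1) and \eqref{eq:source}, both $u_*$ and $v$ are continuous in time with values in $L^2_{\rm loc}$. Equation \eqref{eq:outer} can be written as
\[
g_t-a\Delta g-\gamma b|g|^qg=\dv f_1+f_0,
\]
with compactly supported $f_1\in L^2_{t,x}$ and $f_0\in L^1_tL^2_x$. We view this as a linear equation with a bounded potential. Its Picard iteration converges in both $C_tC_0$ and $C_tL^2$, so $g\in C_tL^2$.

On closed time intervals not containing $T$, the function $u$ is a bounded solution in $C_tL^2$, so the energy identity holds there. Letting an endpoint tend to $T$ shows that the total dissipation is finite. By continuity at $T$, $u$ is a weak solution on $[0,T+t_0]$. We continue it by any weak solution with datum $u(T+t_0)$.

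Away from $r=r_*$, the source \eqref{eq:source} lies in $L^1_tL^\infty_r$. Near $r=r_*$ it lies in $L^1_{t,r}$, and the heat kernel is bounded away from the diagonal. Hence $v$, and with it $u$, is locally bounded away from $\{r=r_*,\ t=T\}$. By parabolic regularity $u$ is classical there. The blowup rate follows from Proposition \ref{prop:before}.

For uniqueness up to $T$ we use the pointwise inequality
\[
\real\big[(N(u)-N(\tilde u))\overline{(u-\tilde u)}\big]\le C|\tilde u|^q|u-\tilde u|^2.
\]
When $|u|/|\tilde u|$ is large the left side is negative, because $\real b<0$. Otherwise the inequality follows from the mean value theorem. We test the difference of the equations against $u-\tilde u$ and apply Gr\"onwall's inequality. If $u,\tilde u$ are weak solutions and $\tilde u$ is bounded on $[0,t_1]$, we get
\begin{equation}\label{eq:ws}
\sup_{t\le t_1}\|u-\tilde u\|_{L^2}^2+\int_0^{t_1}\|u-\tilde u\|_{H^1}^2\,dt\le C(\tilde u,t_1)\|u(0)-\tilde u(0)\|_{L^2}^2.
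\end{equation}

(b) Let $\tilde u$ be the solution with datum $\bar u$. Choose $t_1>0$ so that $\|\tilde u(t)-\bar u\|_\infty\le\mu^3/2$ on $[0,t_1]$. Let $u$ be a weak solution with $\|u(0)-\bar u\|_{L^2}$ small. By \eqref{eq:ws} and the embedding $H^1(\R)\subset C_0(\R)$, there is $t'\le t_1$ with $u(t')\in C_0$ and $\|u(t')-\tilde u(t')\|_\infty\le\mu^3/2$. Now apply (a) with initial time $t'$.
\end{proof}

\section{Backward, forward and linearized solutions}\label{sec:shooting}

From now on $a$, $b$ and $z$ are given by \eqref{eq:main} and \eqref{eq:z}. Constants are independent of $h$, and they are uniform when the other parameters vary in compact sets.

Both the profile equation and its linearization are perturbations of the \emph{free equation}
\begin{equation}\label{eq:free}
af''\pm\Big(\frac y2f'+\zeta f\Big)=0.
\end{equation}
In the variable $x=y/\sqrt a$, its solutions are parabolic cylinder functions \cite[Chapter 8]{Erd}. For $\real\zeta>-\frac12$, the backward equation has the solution $P_\zeta(x)=\pi^{-1/2}\Gamma(\zeta+\frac12)U(\zeta,\frac12,x^2/4)$, $x>0$, where $U$ is Tricomi's function. It extends to an entire function of $x$ and is analytic in $\zeta$. We have $P_0\equiv1$ and
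\begin{equation}\label{eq:P}
P_\zeta(0)=1,\qquad P_\zeta'(0)=-F(\zeta),\qquad P_\zeta(x)=c_\zeta x^{-2\zeta}\big(1+O(x^{-2})\big)\quad\text{for }|\arg x|\le\tfrac{2\pi}3,
\end{equation}
with $c_\zeta\ne0$. The forward equation has the solutions
\[
\hat P_\zeta(x)=\frac{P_\zeta(ix)+P_\zeta(-ix)}{2\cos\pi\zeta},\qquad\hat E_\zeta(x)=e^{-x^2/4}P_{1/2-\zeta}(x).
\]
The function $\hat P_\zeta$ is even, and for $|\arg x|\le\pi/8$ it has the same asymptotics \eqref{eq:P} as $P_\zeta$. Since $(\Gamma'/\Gamma)(1)-(\Gamma'/\Gamma)(\frac12)=\ell$, we have, as $\zeta\to0$,
\begin{equation}\label{eq:Fexp}
F(\zeta)=\sqrt\pi\,\zeta\big(1-\ell\zeta+O(\zeta^2)\big),\qquad F(\tfrac12-\zeta)=\pi^{-1/2}\big(1-\ell\zeta+O(\zeta^2)\big).
\end{equation}
Stirling's formula gives, for large $\zeta$ with $|\arg\zeta|\le3\pi/4$,
\begin{equation}\label{eq:Stirling}
F(\zeta)=\zeta^{1/2}+O(|\zeta|^{-1/2}),\qquad F'(\zeta)=O(|\zeta|^{-1/2}).
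\end{equation}

We match solutions at a point $y_1\in(0,1]$ that does not depend on $h$. For a function $Q$ given near $y_1$, let $Q^\flat$ be the solution of \eqref{eq:free}, with $\zeta=z$, which has the same Cauchy data at $y_1$. We put
\[
\m(Q)=\Big(\frac{h|Q^\flat(0)|^\sigma}{\sqrt2\sin\theta},\ |\mathfrak d|,\ -\frac{\arg\mathfrak d}h\Big)\in\R^3,\qquad\text{where }\mathfrak d=\frac{i\sqrt a\,(Q^\flat)'(0)}{hQ^\flat(0)}.
\]
If two solutions of \eqref{eq:profile} have the same value of $\m$, their Cauchy data at $y_1$ agree up to a phase factor. They can then be joined after rotating one of them.

\begin{proposition}\label{prop:profiles}
Let $\eta,\nu,M,\tilde M,\beta$ vary in a compact subset of $(0,\infty)$, and $\tilde\beta$ in a compact subset of $\R$. If $\theta$ is small, there is $y_1$ such that the following holds for small $h$. The equations \eqref{eq:profile} have nowhere vanishing solutions $Q_0,\hat Q_0$ on $[0,y_1]$, with zero derivative at the origin, and $Q_\infty,\hat Q_\infty$ on $[y_1,\infty)$, such that
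\begin{align}
\m(Q_0),\ \m(\hat Q_0)&=(M,\ M,\ \eta)+O(h),\label{eq:m0}\\
\m(Q_\infty)&=\big(\tilde M,\ \sqrt\pi\,\nu,\ \nu^{-1}+\ell\nu\big)+O(h),\label{eq:m1}\\
\m(\hat Q_\infty)&=\big(\tilde Me^{(2\tilde\beta+\beta^2-\pi^2\nu^2)/4},\ \beta/\sqrt\pi,\ \tilde\beta/\beta+\beta+\ell\nu\big)+O(h).\label{eq:m2}
\end{align}
The left sides are continuous in the parameters. The functions $Q_\infty$ and $\hat Q_\infty$ have the asymptotics required in (H1), with a common $p$ that does not depend on $\beta$ or $\tilde\beta$.
\end{proposition}

We turn to the eigenvalue problem. Let $Q$ be an even profile, backward or forward, obtained by joining solutions from Proposition \ref{prop:profiles}. Put $V=|Q|^q$ and $R=Q/Q(0)$. For the quantities $a,b,z,\kappa,R$, a subscript $1$ denotes the quantity itself and a subscript $2$ its complex conjugate. We write a perturbation as $Q(0)\phi_1$ and treat $\phi_2=\overline{\phi_1}$ as an independent unknown. The complexified eigenvalue problem is then
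\begin{equation}\label{eq:eig}
a_j\phi_j''\pm\Big(\frac y2\phi_j'+\zeta_j\phi_j\Big)+b_jV\big(R_jw+h^2\phi_j\big)=0,\qquad w=\frac12\Big(\frac{\phi_1}{R_1}+\frac{\phi_2}{R_2}\Big),
\end{equation}
for $j=1,2$, where $\zeta_j=z_j\mp\lambda$. Even and odd solutions can be treated separately.

\begin{proposition}\label{prop:bounded}
Let $\Omega$ be a bounded open set with closure in $\{\real\lambda>-\frac14\}$. Let $\Phi(\lambda)=F(\lambda)$ in the backward case and $\Phi(\lambda)=F(\lambda+\frac12)$ in the forward case. For small $h$ there are analytic functions on $\Omega$,
\begin{align}
H_e(\lambda)&=2\Phi^2-M(\eta\Phi\mp\nu\Phi')+M^2+O(h),\label{eq:He}\\
H_o(\lambda)&=\Phi+C_h+O(h),\label{eq:Ho}
\end{align}
where $C_h$ does not depend on $\lambda$, with the following properties. In the forward case, every zero of $H_e$ is an eigenvalue on $\X$. In the backward case, every eigenvalue in $\Omega$ on the even (odd) part of $C_0$ is a zero of $H_e$ ($H_o$). It is algebraically simple on that part if the zero is simple.
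\end{proposition}

\begin{proposition}\label{prop:large}
If $\theta$ is small, there is $\lambda_*$ such that, for all small $h$, the operator $L_Q$ has no eigenvalue on $C_0$ with $\real\lambda\ge-\gamma/2$ and $|\lambda|\ge\lambda_*$.
\end{proposition}

\section{Existence of a stable profile with an unstable continuation}\label{sec:existence}

We need one more property of $F$.

\begin{lemma}\label{lem:F}
Let $\lambda_0>-\frac12$. In the half-plane $\real\lambda>-\frac12$, the function $F(\lambda)-F(\lambda_0)$ vanishes only at $\lambda_0$, and this zero is simple.
\end{lemma}

\begin{proof}
For $\imag\lambda>0$, Euler's product gives
\[
\arg F(\lambda)=\sum_{n\ge0}\big(\arg(\lambda+n)-\arg(\lambda+n+\tfrac12)\big)\in(0,\arg\lambda).
\]
So $F$ preserves the upper half-plane and, by symmetry, the lower one. It follows also that $F'>0$ on $(-\frac12,\infty)$.
\end{proof}

\begin{theorem}\label{thm:spectral}
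There is $\eta_0$ with the following property. For every compact interval $J\subset(\eta_0,\infty)$ there is $\theta_0>0$, and for every compact interval $J'\subset(0,\theta_0)$ there is $\sigma_0$, such that (H1)--(H3) hold whenever $\eta\in J$, $\theta\in J'$ and $\sigma\ge\sigma_0$.
\end{theorem}

\begin{proof}
Let $\nu_0$ be the smaller root of \eqref{eq:branch}. It is simple, and $\nu_0\to0$ and $\eta\nu_0\to1$ as $\eta\to\infty$. The limiting equations below involve only $\eta$. We can therefore fix $\eta_0$ and the compact parameter ranges before choosing $\theta$ and $h$. We use twice that a continuous $O(h)$ perturbation of a smooth map with a non-degenerate zero has a zero at distance $O(h)$ from it. This follows from Brouwer's theorem.

\emph{The backward profile.} By \eqref{eq:m0} and \eqref{eq:m1}, the equation $\m(Q_0)=\m(Q_\infty)$ for $(M,\tilde M,\nu)$ has in the limit the non-degenerate solution
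\[
\nu=\nu_0,\qquad M=\tilde M=\sqrt\pi\,\nu_0.
\]
It is thus solvable for small $h$. Joining the two solutions and reflecting evenly gives $Q$.

\emph{The forward profile.} We keep the values of $\nu$ and $\tilde M$ just found, and denote the parameter of $\hat Q_0$ by $\hat M$. By \eqref{eq:m0} and \eqref{eq:m2}, the equation $\m(\hat Q_0)=\m(\hat Q_\infty)$ for $(\hat M,\beta,\tilde\beta)$ reduces in the limit to
\[
\hat M=\frac\beta{\sqrt\pi},\qquad\tilde\beta=\frac\beta{\nu_0}-\beta^2,\qquad2\log\frac\beta{\pi\nu_0}=\frac\beta{\nu_0}-\frac{\beta^2}2-\frac{\pi^2\nu_0^2}2.
\]
With $\beta=t/\nu_0$ the last equation reads
\[
t-\frac{t^2}2=\nu_0^2\Big(2\log\frac t{\pi\nu_0^2}+\frac{\pi^2\nu_0^2}2\Big).
\]
For small $\nu_0$ it has a simple root $t$, and $t\to2$ as $\nu_0\to0$. This gives $\hat Q$. In both constructions we rotate only the solution at zero, so (H1) holds.

\emph{Stability of $Q$.} By \eqref{eq:He}, as $h\to0$ the function $H_e$ converges to
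\[
D=F(2F-\sqrt\pi)-\sqrt\pi\,\nu_0^2\big(\ell F+F'-\sqrt\pi\big).
\]
We have $F(0)=0$ and $F(1)=\sqrt\pi/2$. By Lemma \ref{lem:F}, the first term has exactly two zeros in $\real\lambda\ge-\frac18$. The second term is $O(\nu_0^2(1+|F|))$ there. By \eqref{eq:Stirling} and Rouch\'e's theorem, if $\nu_0$ is small then $D$ has exactly two zeros in this half-plane, counted with multiplicity. They are close to $0$ and $1$.

Take $\lambda_*\ge2$ from Proposition \ref{prop:large}. For small $h$, the function $H_e$ has exactly two zeros in the region $\real\lambda\ge-\frac18$, $|\lambda|\le\lambda_*$. By \eqref{eq:modes} they are $0$ and $1$, so both are simple. The odd eigenfunction $Q'$ gives $H_o(\frac12)=0$. Hence \eqref{eq:Ho} becomes $H_o=F-F(\frac12)+O(h)$. By Lemma \ref{lem:F} and Rouch\'e's theorem, $\frac12$ is the only zero of $H_o$ in the region, and it is simple. Propositions \ref{prop:bounded} and \ref{prop:large} now give (H2).

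\emph{Instability of $\hat Q$.} Here $H_e$ converges to $\hat D=2\Phi^2-\hat M(\eta\Phi-\nu_0\Phi')+\hat M^2$. As $\nu_0\to0$ we have $\nu_0\hat M\to2/\sqrt\pi=F(\frac32)$, and so
\[
\nu_0^2\hat D(\lambda)\to\frac2{\sqrt\pi}\Big(F(\tfrac32)-F(\lambda+\tfrac12)\Big)
\]
locally uniformly. For small $\nu_0$, and then small $h$, Hurwitz's theorem gives a zero of $H_e$ with $|\lambda-1|<\frac12$. This proves (H3).
\end{proof}

For fixed large $\sigma$, the map \eqref{eq:param} takes the interior of $J'\times J$ to an open subset of $(0,\infty)^2$. Theorem \ref{thm:informal} thus follows from Theorems \ref{thm:main} and \ref{thm:spectral}. It remains to prove the three propositions of Section \ref{sec:shooting}.

\section{Profiles at infinity}\label{sec:infinity}

In this section $y_1\in(0,1]$ is arbitrary but fixed. Define $A>0$ by $A^\sigma=\sqrt2\tilde Mh^{-1}\sin\theta$, and note that $A\to1$ as $h\to0$. We construct $Q_\infty$ and $\hat Q_\infty$ as perturbations of the free solution $Q_{\rm lin}(y)=Af(y/\sqrt a)$, where
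\[
f=P_z\quad\text{(backward)},\qquad f=\hat P_z+(ih\beta+h^2\tilde\beta)\hat E_z\quad\text{(forward)}.
\]
The first lemma shows that the nonlinearity is exponentially small on these functions.

\begin{lemma}\label{lem:modulus}
Let $\theta$ be small, depending only on the ranges of $\nu$ and $\beta$. Then for small $h$ and $y\ge y_1$ we have $|Q_{\rm lin}|\asymp y^{-2\gamma}$ and $|Q_{\rm lin}|^q\le Ce^{-c/h}y^{-2}$.
\end{lemma}

\begin{proof}
After multiplication by $(1+x)^{2\zeta}$, the functions $P_\zeta$, $\hat P_\zeta$ and $\hat E_\zeta$ are analytic and bounded for $|\zeta|\le\frac14$ and $|\arg x|\le\pi/8$. Expanding at $\zeta=0$, we get, uniformly in this sector,
\begin{equation}\label{eq:logf}
\log f(x)=-2h^2\log(1+x)+ih\Theta(x)+O(h^2).
\end{equation}
Here $\Theta=\nu\partial_\zeta P_\zeta|_{\zeta=0}$ in the backward case and $\Theta=\nu\partial_\zeta\hat P_\zeta|_{\zeta=0}+\beta\hat E_0$ in the forward case. The function $\Theta$ is entire and real on the real axis, and $\Theta+2\nu\log(1+x)$ is bounded in the sector. By Cauchy's estimates, $|\Theta''|\le C(1+|x|)^{-2}$ for $|\arg x|\le\pi/16$.

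Differentiating \eqref{eq:free} in $\zeta$, we find in the two cases
\[
\Theta'(x)=-\nu e^{x^2/4}\int_x^\infty e^{-t^2/4}\,dt,\qquad\Theta'(x)=-e^{-x^2/4}\Big(\nu\int_0^xe^{t^2/4}\,dt+\frac\beta{\sqrt\pi}\Big).
\]
In both cases $\Theta'(y)\le-c/(1+y)$ for $y\ge0$. For small $\theta$, Taylor's formula gives
\[
\imag\Theta(ye^{-i\theta})=-y\Theta'(y)\sin\theta+O\Big(\frac{\theta^2y^2}{(1+y)^2}\Big)\ge\frac{c\,\theta y}{1+y}.
\]
The left side is also bounded above. Both claims follow from the real part of \eqref{eq:logf}, since $q=h^{-2}$ and $A^q\le Ch^{-2}$.
\end{proof}

Equation \eqref{eq:free} has solutions $f_1\sim y^{-2\zeta}$ and $f_2\sim e^{\mp y^2/4a}y^{2\zeta-1}$ as $y\to\infty$. They are analytic in $\zeta$, their asymptotics can be differentiated, and their Wronskian is $\mathcal W=\mp(2a)^{-1}e^{\mp y^2/4a}$. A right inverse of the operator in \eqref{eq:free} is
\[
\mathcal Kg(y)=f_1(y)\int_y^\infty\frac{f_2g}{a\mathcal W}-f_2(y)\int_y^{y_*}\frac{f_1g}{a\mathcal W}.
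\]
We use it in three cases, each with a weight $\varpi$:
\begin{enumerate}
\item[(1)] backward, with $\varpi=|y^{-2\zeta}|$ and $y_*=\infty$;
\item[(2)] forward, with $\varpi=|y^{-2\zeta}|$ and $y_*=y_1$;
\item[(3)] forward, with $\varpi=|e^{-y^2/4a}y^{2\zeta-1}|$ and $y_*=\infty$.
\end{enumerate}
Suppose that $|g|\le\varpi y^{-2}$. In each case one integrand is $O(y^{-3})$. The other is a Gaussian times a power, and its integral gains a factor $y^{-1}$. For $y\ge y_1$ and bounded $\zeta$ we conclude that
\begin{equation}\label{eq:K}
|\mathcal Kg|\le C\varpi y^{-2},\qquad|(\mathcal Kg)'|\le C\varpi y^{-1}.
\end{equation}

\begin{proof}[Proof of Proposition \ref{prop:profiles}, solutions at infinity]
We solve $\varphi=-\mathcal KN(Q_{\rm lin}+\varphi)$ in the set $|\varphi|\le h^2y^{-2\gamma-2}$, using case (1) or (2) with $\zeta=z$. In this set $|\varphi/Q_{\rm lin}|\le C/q$, so Lemma \ref{lem:modulus} gives
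\begin{equation}\label{eq:Vtail}
|Q_{\rm lin}+\varphi|^q\le Ce^{-c/h}y^{-2}.
\end{equation}
Also $|DN(u)|\le C|u|^q$, uniformly in $q$. By \eqref{eq:K} the map is a contraction, and its fixed point satisfies
\[
y^2|\varphi|+y|\varphi'|\le Ce^{-c/h}y^{-2\gamma}.
\]
The solution $Q_{\rm lin}+\varphi$ does not vanish and is continuous in the parameters. It has the asymptotics in (H1), with $p=Ac_za^z$. Its Cauchy data at $y_1$ are exponentially close to those of $Q_{\rm lin}$, so it suffices to compute $\m(Q_{\rm lin})$.

In the backward case $f(0)=1$. Since $z=ih\nu(1-ih/\nu)$, \eqref{eq:Fexp} gives
\[
\mathfrak d=-iF(z)/h=\sqrt\pi\,\nu\exp\big(-ih(\nu^{-1}+\ell\nu)+O(h^2)\big).
\]
This is \eqref{eq:m1}. In the forward case
\[
f(0)=\frac1{\cos\pi z}+ih\beta+h^2\tilde\beta=1+ih\beta+h^2\Big(\tilde\beta-\frac{\pi^2\nu^2}2\Big)+O(h^3).
\]
Hence $\sigma\log|f(0)|=(2\tilde\beta+\beta^2-\pi^2\nu^2)/4+O(h)$, and
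\[
\mathfrak d=\frac{(\beta-ih\tilde\beta)F(\frac12-z)}{f(0)}=\frac\beta{\sqrt\pi}\exp\big(-ih(\tilde\beta/\beta+\ell\nu+\beta)+O(h^2)\big).
\]
This is \eqref{eq:m2}.
\end{proof}

\section{Profiles at zero}\label{sec:zero}

The two signs can be treated together. Put $k=\frac12M\sin\theta$. Let $Q$ solve \eqref{eq:profile} with $Q(0)>0$, $Q(0)^q=2k^2h^{-2}$ and $Q'(0)=0$. We use the notation
\[
X=y/h,\qquad X_1=y_1/h,\qquad W(X)=h^2V(hX),\qquad W_0(X)=2k^2\sech^2kX.
\]

\begin{lemma}\label{lem:layer}
There is $y_1\in(0,1]$ such that for small $h$ the solution exists and does not vanish on $[0,y_1]$. For $0\le X\le X_1$ it satisfies
\[
|R(hX)-1|\le Ch^2X,\qquad|W(X)-W_0(X)|\le Che^{-cX}.
\]
\end{lemma}

\begin{proof}
Write $R(hX)=e^{h^2\Psi(X)}$ and $f=\real\Psi$, so that $W=2k^2e^f$. Then $\Psi(0)=\Psi'(0)=0$ and
\[
\Psi''+2k^2\kappa e^f=E:=-h^2(\Psi')^2\mp a^{-1}\big(\tfrac12h^2X\Psi'+z\big).
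\]
Since $\real\kappa=1$, we have $f''+2k^2e^f=\real E$. For $E=0$ the solution is $f_0=-2\log\cosh kX$.

Assume that $|\Psi'|\le B$ on an initial part of $[0,X_1]$, and that $y_1\le B^{-1}$ and $h\le B^{-2}$. Then $|E|\le C_1h$ there, with $C_1$ independent of $B$. For small $h$, the function $f$ is close to $f_0$ in $C^1[0,1]$. Thus $f'(1)\le-2c$, where $c=\frac12k\tanh k$. Since $f''\le C_1h$, we get $f'\le-2c+C_1y_1\le-c$ for $X\ge1$, provided $y_1$ is small. So $e^f\le C_2e^{-cX}$, and integration gives
\[
|\Psi'|\le2k^2|\kappa|C_2/c+C_1.
\]
We take $B$ to be twice the right side. By continuity, the bounds then hold on all of $[0,X_1]$. This proves the first estimate.

For the second we note that
\[
|f-f_0|(X)\le ChX^2+C\int_0^X(X-X')e^{-cX'}|f-f_0|(X')\,dX'.
\]
Gr\"onwall's inequality for $\jb X^{-2}|f-f_0|$ gives $|f-f_0|\le Ch\jb X^2$. The estimate follows, with a smaller $c$.
\end{proof}

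In particular, the real number
\begin{equation}\label{eq:mass}
m:=\int_0^{X_1}W\,dX\quad\text{satisfies}\quad m=M\sin\theta+O(h).
\end{equation}

Let $e$ and $o$ be the solutions of \eqref{eq:free} with Cauchy data $(1,0)$ and $(0,1)$ at the origin. For bounded $\zeta$ and $0\le y\le1$, the functions $e$ and $o/y$ and the Wronskian $\mathcal W_0=eo'-e'o$ are all $1+O(y^2)$. Suppose that $\varphi$ solves \eqref{eq:free} with right side $-ag$. Variation of constants gives $\varphi=\mathcal Ae+\mathcal Bo$, where
\begin{equation}\label{eq:voc}
\mathcal A'=og/\mathcal W_0,\qquad\mathcal B'=-eg/\mathcal W_0,\qquad\varphi^\flat(0)=\mathcal A(y_1),\qquad(\varphi^\flat)'(0)=\mathcal B(y_1).
\end{equation}

\begin{proof}[Proof of Proposition \ref{prop:profiles}, solutions at zero]
We apply \eqref{eq:voc} to $R$, with $g=h^2\kappa VR$. By Lemma \ref{lem:layer} and the identity $\int_0^\infty XW_0\,dX=2\log2$,
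\[
R^\flat(0)=1+h^2\kappa\big(2\log2+O(h)\big),\qquad(R^\flat)'(0)=-h\kappa m\big(1+O(h^2)\big).
\]
The first formula gives $h^2|Q^\flat(0)|^q=8k^2+O(h)=2M^2\sin^2\theta+O(h)$. Together they give
\[
\mathfrak d=-i\frac b{\sqrt a}\,m\big(1+O(h^2)\big)=\frac{me^{-i\eta h}}{\sin(\theta+\eta h)}\big(1+O(h^2)\big).
\]
Since $m$ is real, \eqref{eq:mass} yields \eqref{eq:m0}.
\end{proof}

\section{Linearized solutions at infinity}\label{sec:lin-infinity}

Let $\lambda\in\Omega$. Since $|R_1|=|R_2|$, \eqref{eq:Vtail} shows that the last term in \eqref{eq:eig} is bounded by $Ce^{-c/h}y^{-2}|\phi|$ for $y\ge y_1$. For $j=1,2$, consider the free solution whose $j$th component is $P_{\zeta_j}(y/\sqrt{a_j})$ in the backward case, or $\hat E_{\zeta_j}(y/\sqrt{a_j})$ in the forward case, and whose other component is zero.

We apply \eqref{eq:K} in case (1) or (3); the weight is the same for both components. A Neumann series gives two solutions $Y_1,Y_2$ of \eqref{eq:eig} which are $O(\varpi)$ and analytic in $\lambda$. Their Cauchy data at $y_1$ are exponentially close to those of the two free solutions.

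In the forward case $Y_1$ and $Y_2$ decay like a Gaussian. In the backward case they are polynomially bounded, and by Cauchy's formula so are their derivatives in $\lambda$. In that case they also span the space of polynomially bounded solutions. Indeed, splitting each component along $f_1$ and $f_2$ turns \eqref{eq:eig}, for large $y$, into a diagonal first order system with a perturbation of size $O(y^{-3})$. By Levinson's theorem \cite[Theorem 1.3.1]{Eas}, there are two further solutions asymptotic to $f_2$ in one component each. Every non-trivial combination of these grows like a Gaussian.

We define $\phi^\flat$ componentwise, using the exponents $\zeta_j$. We also put $n_1=i$, $n_2=-i$ and
\begin{equation}\label{eq:omega}
\omega_j=\frac{b_j}{\sqrt{a_j}}=\frac{n_je^{-n_j\eta h}}{\sin(\theta+\eta h)},\qquad\Phi_j=\Phi(\lambda\mp z_j)=\Phi\mp n_jh\nu\Phi'+O(h^2).
\end{equation}
By \eqref{eq:P}, a solution $\phi$ lies in the span of $Y_1,Y_2$ if and only if
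\begin{equation}\label{eq:Lambda}
\Lambda_j(\phi):=\frac h{\omega_j}\Big(\sqrt{a_j}\,(\phi_j^\flat)'(0)+\Phi_j\phi_j^\flat(0)+\big(\mathcal E\phi^\flat(0)\big)_j\Big)=0,\qquad j=1,2.
\end{equation}
Here $\mathcal E(\lambda)=O(e^{-c/h})$ is an analytic $2\times2$ matrix.

Let $Z=(Z_1,Z_2)$ be a basis of the even, or of the odd, solutions of \eqref{eq:eig}, with Cauchy data at zero independent of $\lambda$. Up to constant factors fixed in the next section, $H_e$ and $H_o$ are the determinants $\det(\Lambda_j(Z_l))$. Their zeros are then related to the eigenvalues as stated in Proposition \ref{prop:bounded}, and we only have to check the claim on multiplicity.

At a simple zero $\lambda_0$ the eigenspace of the given parity is at most one-dimensional. Suppose that $\phi=Z\mathbf v=Y\mathbf w$ is an eigenfunction and that $(L_Q-\lambda_0)\tilde\phi=\phi$, with $\tilde\phi$ bounded and of the same parity. Both $\partial_\lambda Z\,\mathbf v$ and $\partial_\lambda Y\,\mathbf w$ solve the same inhomogeneous equation as $\tilde\phi$. Hence
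\[
\tilde\phi=\partial_\lambda Z\,\mathbf v+Z\tilde{\mathbf v}=\partial_\lambda Y\,\mathbf w+Y\tilde{\mathbf w}
\]
for some vectors $\tilde{\mathbf v},\tilde{\mathbf w}$. It follows that $\Lambda\big(Z(\lambda)(\mathbf v+(\lambda-\lambda_0)\tilde{\mathbf v})\big)=O((\lambda-\lambda_0)^2)$. The determinant then has a double zero, a contradiction.

\section{Linearized solutions at zero}\label{sec:lin-zero}

We finish the proof of Proposition \ref{prop:bounded} by establishing \eqref{eq:He} and \eqref{eq:Ho}. Apply \eqref{eq:voc} to each component of \eqref{eq:eig}, and write $\phi_j=A_je_j+h^{-1}B_jo_j$. In the variable $X$,
\begin{equation}\label{eq:AB}
\begin{aligned}
\partial_XA_j&=\kappa_jXW\big(R_jw+h^2\phi_j\big)\big(1+O(h^2X^2)\big),\\
\partial_XB_j&=-\kappa_jW\big(R_jw+h^2\phi_j\big)\big(1+O(h^2X^2)\big).
\end{aligned}
\end{equation}
For bounded $(A,B)$, \eqref{eq:Lambda} becomes
\[
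\Lambda_j=\frac{B_j(X_1)}{\kappa_j}+\frac{h\Phi_jA_j(X_1)}{\omega_j}+O(e^{-c/h}).
\]

By Lemma \ref{lem:layer}, the coefficient matrix of \eqref{eq:AB} is $O(e^{-cX})$. It differs by $O(h^2e^{-cX})$ from that of the model system
\[
\partial_XA_j=\kappa_jXW\mathsf w,\qquad\partial_XB_j=-\kappa_jW\mathsf w,\qquad\mathsf w=\tfrac12\textstyle\sum_j(A_j+XB_j).
\]
By Gr\"onwall's inequality, solutions of the two systems with the same bounded initial data differ by $O(h^2)$ on $[0,X_1]$.

The model system does not involve $\lambda$. Put $\mathbf 1=(1,1)$, $\mathbf n=(n_1,n_2)$ and $\boldsymbol\kappa=(\kappa_1,\kappa_2)$. Then $(A,B)=(\mathbf n,0)$ and $(0,\mathbf n)$ are constant solutions. Since $\kappa_1+\kappa_2=2$, further solutions are
\[
(A,B)=\big((\mathsf w-X\mathsf w')\boldsymbol\kappa,\ \mathsf w'\boldsymbol\kappa\big),\qquad\text{where }\mathsf w''+W\mathsf w=0.
\]
Denote by $(p_e,r_e)$ and $(p_o,r_o)$ the values of $(\mathsf w-X\mathsf w',\mathsf w')$ at $X_1$ for the Cauchy data $(1,0)$ and $(0,1)$. With $W_0$ in place of $W$, the corresponding solutions are $1-kX\tanh kX$ and $k^{-1}\tanh kX$. Lemma \ref{lem:layer} and Gr\"onwall's inequality therefore give
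\[
(p_e,r_e)=(1,-k)+O(h),\qquad(p_o,r_o)=(k^{-1},0)+O(h).
\]

\emph{Even solutions.} Let $Z_1$ and $Z_2$ have the initial data $(A,B)=(\boldsymbol\kappa,0)$ and $(\mathbf n,0)$. Then $\Lambda_j(Z_1)=r_e+h\Phi p_e/\sqrt{a_j}+O(h^2)$. Since $1/\sqrt{a_j}=\cos\theta-n_j\sin\theta$, this means
\[
\Lambda(Z_1)=\big(-k+O(h)\big)\mathbf 1+\big(-h\Phi\sin\theta+O(h^2)\big)\mathbf n.
\]
For $Z_2$ we need one more order. Here $A=\mathbf n+O(h^2)$, and both $w$ and $\phi_j-n_j$ are $O(h^2\jb X^3)$. Inserting this into \eqref{eq:AB} gives
\[
B_j(X_1)/\kappa_j=-I-h^2mn_j+O(h^4),\qquad I:=\int_0^{X_1}Ww\,dX=O(h^2).
\]
The number $I$ does not depend on $j$, so it contributes only to the coefficient of $\mathbf 1$. By \eqref{eq:omega} and \eqref{eq:mass},
\[
\Lambda(Z_2)=\big(h\Phi\sin\theta+O(h^2)\big)\mathbf 1+\big(h^2(\eta\Phi\mp\nu\Phi'-M)\sin\theta+O(h^3)\big)\mathbf n.
\]
Recall that $k=\frac12M\sin\theta$. The determinant in the basis $\mathbf 1,\mathbf n$ is thus
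\[
\tfrac12h^2\sin^2\theta\,\big(2\Phi^2-M(\eta\Phi\mp\nu\Phi')+M^2+O(h)\big),
\]
which gives \eqref{eq:He}.

\emph{Odd solutions.} Let $Z_1$ and $Z_2$ have the initial data $(0,\boldsymbol\kappa)$ and $(0,\mathbf n)$. Then
\[
\kappa_j\Lambda_j(Z_1)=\kappa_jr_o+h\Phi p_o\kappa_j/\sqrt{a_j}+O(h^2),\qquad\kappa_j\Lambda_j(Z_2)=n_j+O(h^2).
\]
The determinant of these two vectors is
\[
-2i\big(r_o+h\Phi p_o\real(\kappa/\sqrt a)\big)+O(h^2).
\]
We have $\real(\kappa/\sqrt a)=2\cos\theta+O(h)$, and $r_o,p_o$ do not depend on $\lambda$. Dividing by $-2ihp_o\real(\kappa/\sqrt a)$ gives \eqref{eq:Ho}. \qed

\section{Absence of large eigenvalues}\label{sec:large}

The layer around the origin could have instabilities of its own, with $|\lambda|$ as large as $h^{-2}$. We exclude them by a Birman--Schwinger argument. We begin with the limiting operator.

Let $\mathcal H=L^2(\R,\frac12\sech^2x\,dx)$, and note that the measure has total mass one. For $\real s>0$ put
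\[
G_s(x)=-\tfrac12|x|e^{-s|x|},\qquad\mathcal B_sw=G_s*(2w\sech^2).
\]

\begin{lemma}\label{lem:BS}
There are absolute constants $\theta_1,c>0$ such that for $|\arg s|\le\pi/4+\theta_1$,
\[
\real\langle\mathcal B_sw,w\rangle_{\mathcal H}\le
\begin{cases}
(1-c\min(|s|,1))\,\|w\|_{\mathcal H}^2&\text{if $w$ is odd},\\
(1-c)\,\|w\|_{\mathcal H}^2&\text{if $w$ is even}.
\end{cases}
\]
\end{lemma}

\begin{proof}
\emph{Odd functions.} On the half-line the kernel is
\[
G_s(x-x')-G_s(x+x')=\frac12\int_{|x-x'|}^{x+x'}(1-st)e^{-st}\,dt.
\]
If $\xi=\real\zeta\ge|\zeta|/\sqrt3$, then $|1-\zeta|^2\le1-2\xi+3\xi^2\le e^{3\xi/2}$, and so $|(1-\zeta)e^{-\zeta}|\le e^{-\xi/4}$. The interval of integration has midpoint $\max(x,x')$ and length $2\min(x,x')$. For small $\theta_1$ we obtain
\begin{equation}\label{eq:dom}
|G_s(x-x')-G_s(x+x')|\le\min(x,x')\,\frac{1+e^{-\max(x,x')\real s/4}}2.
\end{equation}
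Now $\int_0^\infty\min(x,x')\,2\sech^2x'\tanh x'\,dx'=\tanh x$, and the range $x'\ge1$ contributes at least $c\tanh x$ to this integral. The Schur test with the function $\tanh$ bounds the norm of $\mathcal B_s$ on odd functions by $1-c\min(|s|,1)$.

\emph{Even functions.} Rotating $s$ by an angle $\theta_1$ changes $G_s(x)$ by $O(\theta_1|x|)$, and hence $\mathcal B_s$ by $O(\theta_1)$ in norm. It therefore suffices to treat $|\arg s|\le\pi/4$. If $\real s\ge\frac34$, then $\|\mathcal B_s\|\le4\sup|G_s|\le\frac8{3e}<1$. So let $\real s\le\frac34$. We write $w=w_0+w_\perp$, where $w_0$ is constant and $w_\perp$ has mean zero, and estimate the three blocks of $\mathcal B_s$.

First, the Fourier transform of $G_s$ is $(\xi^2-s^2)/(\xi^2+s^2)^2$. Since $\real s^2\ge0$, its modulus is at most $\xi^{-2}$. The Legendre polynomials in $\tanh x$ form an orthogonal basis of $\mathcal H$ and satisfy $-\varphi_n''=n(n+1)\varphi_n\sech^2$. The expansion of $w_\perp$ contains only indices $n\ge2$, and therefore
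\[
|\langle\mathcal B_sw_\perp,w_\perp\rangle|\le\tfrac14\|2w_\perp\sech^2\|_{\dot H^{-1}}^2\le\max_{n\ge2}\frac2{n(n+1)}\|w_\perp\|^2=\tfrac13\|w_\perp\|^2.
\]

Second, the even function $f=\mathcal B_s1$ has derivative $G_s*(2\sech^2)'$. By \eqref{eq:dom}, $|f'(x)|\le2\tanh x$ for $x>0$. So $f$ is a $1$-Lipschitz function of $\log(1-\tanh^2x)$. Under our measure $\tanh x$ is uniformly distributed on $(-1,1)$, and $\log(1-\tanh^2x)$ has variance $4-\pi^2/3$. This bounds the variance of $f$. As the kernel is symmetric,
\[
|\langle\mathcal B_s1,w_\perp\rangle|,\ |\langle\mathcal B_sw_\perp,1\rangle|\le\sqrt{4-\pi^2/3}\,\|w_\perp\|.
\]

Third, $\langle\mathcal B_s1,1\rangle=-2\int_0^\infty te^{-st}g(t)\,dt$. Here $g$ is the density of $|x-x'|$ for independent $x,x'$ with density $g_0=\frac12\sech^2$. We have $\int_0^\infty tg\,dt=1$ and
\[
g(t)=2\|g_0\|_{L^2}^2-\|g_0-g_0(\cdot+t)\|_{L^2}^2\ge2\|g_0\|_{L^2}^2-t^2\|g_0'\|_{L^2}^2=\tfrac23-\tfrac4{15}t^2.
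\]
Moreover $\real e^{-\zeta}\ge(1-\real\zeta)_+-\frac1{14}$ for $|\arg\zeta|\le\pi/4$. This holds because $e^{-t}\cos t\ge1-t$ on $[0,1]$ and $e^{-t}\cos t\ge-e^{-3\pi/4}/\sqrt2>-\frac1{14}$ for $t\ge0$. Since
\[
\int_0^{4/3}t\big(1-\tfrac34t\big)\big(\tfrac23-\tfrac4{15}t^2\big)\,dt=\frac{944}{6075}>\frac17,
\]
we get $\real\langle\mathcal B_s1,1\rangle\le-\frac17$.

Together, the three bounds give
\[
\|w\|^2-\real\langle\mathcal B_sw,w\rangle\ge\tfrac87|w_0|^2-2\sqrt{4-\pi^2/3}\,|w_0|\,\|w_\perp\|+\tfrac23\|w_\perp\|^2.
\]
This form is positive definite, because $4-\pi^2/3<\frac34<\frac{16}{21}$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:large}]
Assume $2\theta\le\theta_1$. Let $\phi\ne0$ be an even or odd eigenfunction, with $\real\lambda\ge-\gamma/2$ and $|\lambda|\ge\lambda_*$. The constants below depend on neither $\lambda$ nor $h$. Put
\[
F=F(\lambda),\qquad F_j=F(\zeta_j),\qquad s=hF,\qquad s_j=hF_j.
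\]
If $\lambda_*$ is large, \eqref{eq:Stirling} shows that $|F|$ is large, $|\arg s|\le\pi/4+\theta$ and $s_j=s(1+O(h))$.

\emph{Step 1: the Green function.} Since $\real\zeta_j\ge h^2/2$, the bound on $S$ in Lemma \ref{lem:semigroup} shows that the inverse of $\zeta_j-a_j\partial^2+\frac y2\partial$ has norm at most $Ch^{-2}$ on $L^\infty$. By \eqref{eq:P}, its kernel is
\[
\mathcal G_j(y,y')=\frac{P_{\zeta_j}(y_>/\sqrt{a_j})\,P_{\zeta_j}(-y_</\sqrt{a_j})}{2\sqrt{a_j}F_j}\,e^{-(y')^2/4a_j},
\]
where $y_>=\max(y,y')$ and $y_<=\min(y,y')$. The classical asymptotics of parabolic cylinder functions of large order \cite[Section 8.4]{Erd} state that
\[
P_\zeta(x)=e^{x^2/8-\sqrt\zeta\,x}\big(1+O(|\zeta|^{-1/2})\big)
\]
for bounded complex $x$ and large $\zeta$ with $\real\zeta\ge0$. Thus $e^{F(\zeta)x}P_\zeta(x)$ is uniformly bounded for $|x|\le2$. By \eqref{eq:P} and Cauchy's estimates, it equals $1+O(x^2)$ for $|x|\le1$. On $I=[-y_1,y_1]$ we therefore have
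\begin{equation}\label{eq:Green}
\mathcal G_j(y,y')=\frac{e^{-F_j|y-y'|/\sqrt{a_j}}}{2\sqrt{a_j}F_j}\big(1+O(y^2+(y')^2)\big),\qquad\real\frac{F_j}{\sqrt{a_j}}\ge c|F|.
\end{equation}

\emph{Step 2: reduction to the layer.} By \eqref{eq:eig}, $\phi_j=\int\mathcal G_jb_jV(R_jw+h^2\phi_j)\,dy'$. We have $V\le Ch^{-2}$ on $I$ and $V\le Ce^{-c/h}$ outside $I$. It follows that $\|\phi\|_\infty\le Ch^{-4}\|\phi\|_{L^\infty(I)}$, and then that the integral over $\R\setminus I$ is $O(e^{-c/h})\|\phi\|_{L^\infty(I)}$.

From now on we regard $w$ as a function of $X=y/h$ on $[-X_1,X_1]$, extended by zero. Let $\|w\|_*=\sup\jb X^{-2}|w|$. By \eqref{eq:Green} and Lemma \ref{lem:layer},
\[
\|\phi\|_{L^\infty(I)}\le C|s|^{-1}\|w\|_*+C\big(h^2|s|^{-1}+e^{-c/h}\big)\|\phi\|_{L^\infty(I)}.
\]
Since $h^2/|s|\le h$, the last term can be absorbed. In particular $w\ne0$. We normalize $\|w\|_*=1$, so that $\|\phi\|_{L^\infty(I)}\le C/|s|$. Then for $|X|\le X_1$,
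\begin{equation}\label{eq:phi-layer}
\phi_j=\frac{\omega_j}{2s_j}\int_{-X_1}^{X_1}e^{-s_j|X-X'|/\sqrt{a_j}}\,W(w+h^2\phi_j)\,dX'+O(h\jb X^2),
\end{equation}
and $w=\frac12(\phi_1+\phi_2)+O(h\jb X)$.

\emph{Step 3: cancellation of the leading term.} We split the exponential in \eqref{eq:phi-layer} as $1+(e^{(\cdots)}-1)$. The first part contributes a constant $C_*$ to $\frac12(\phi_1+\phi_2)$. If $\phi$ is odd, then $C_*=0$. In general, \eqref{eq:omega} gives $\omega_1/s_1+\omega_2/s_2=O(h/|s|)$, and so
\[
|C_*|\le C\big(h|s|^{-1}+h^2|s|^{-2}\big)\le C|F|^{-1}.
\]

The second part has a kernel of size $O(|X-X'|)$. Dropping $h^2\phi_j$ and replacing $W$ by $W_0$ therefore costs $O(h\jb X)$. Replacing $s_j$ by $s$ and $\omega_j$ by $n_j/\sin\theta$ changes the kernel by $O(h|X-X'|)$. After these changes, the average of the two kernels at distance $\varrho=|X-X'|$ is
\[
\frac i{4s\sin\theta}\big(e^{-s\varrho e^{-i\theta}}-e^{-s\varrho e^{i\theta}}\big)=\frac12\int_{-1}^1G_{s(\cos\theta+it\sin\theta)}(\varrho)\,dt.
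\]
Let $\mathcal B^\theta w$ be the convolution of this kernel with $W_0w$. We have shown that
\begin{equation}\label{eq:final}
w=\mathcal B^\theta w+C_*+E,\qquad\|E\|_*\le Ch.
\end{equation}
This also holds for $|X|>X_1$, where $w=0$ and $|\mathcal B^\theta w+C_*|\le C\jb X\le Ch\jb X^2$.

\emph{Step 4: conclusion.} Let $\|\cdot\|$ be the norm of $L^2(W_0\,dX)$. We have $\|\cdot\|\le C\|\cdot\|_*$ and $\|\mathcal B^\theta w\|_*\le C\|w\|$. For large $\lambda_*$ and small $h$, \eqref{eq:final} thus implies $\|w\|\asymp1$.

In the variable $x=kX$, the operator $\mathcal B^\theta$ is an average of operators $\mathcal B_{s'}$ with $|s'|\asymp|s|$ and $|\arg s'|\le\pi/4+2\theta$. We take the inner product of \eqref{eq:final} with $w$ and apply Lemma \ref{lem:BS}. In the even case this gives $c\le C(|F|^{-1}+h)$. In the odd case it gives $c\min(h|F|,1)\le Ch$. Both are false if $\lambda_*$ is large and $h$ is small.
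\end{proof}

\end{document}
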